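\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{ques}[lemma]{Question}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\loc}{\mathrm{loc}}

\title{Volumes of balls in Riemannian manifolds and positive mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} Suppose that for a single radius $R$, no $R$-ball in an asymptotically flat $n$-manifold has more volume than a Euclidean $R$-ball. We prove that every end has positive mass, unless the manifold is $\RR^n$. We also prove that a closed enlargeable manifold is flat if its universal cover obeys the same volume bound. There is no assumption on the sign of the scalar curvature.
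\end{abstract}

\maketitle

A complete Riemannian manifold $(M^n,g)$ with $n \ge 3$ is called asymptotically flat if the complement of some compact set is a finite, non-empty union of ends of the following kind. Each end has coordinates identifying it with the exterior of a ball in $\RR^n$, and in these coordinates
$$ \partial^k (g_{ij} - \delta_{ij}) = O(|x|^{-\tau-k}) \quad (0 \le k \le 4), \qquad \Scal = O(|x|^{-p}), $$
where $\tau > (n-2)/2$ and $p > n$. Let $\omega = \omega_n$ be the volume of the Euclidean unit $n$-ball. The (ADM) mass of an end is
$$ m = \frac{1}{2(n-1) n \omega} \lim_{r \to \infty} \int_{|x| = r} \sum_{i,j} (\partial_j g_{ij} - \partial_i g_{jj}) \frac{x_i}{r}. $$
It is independent of the coordinates \cite{Ba}. All our manifolds are smooth and connected, and have no boundary.

The positive mass theorem says that if $\Scal \ge 0$, then $m > 0$ unless $M$ is Euclidean space. It is due to Schoen and Yau \cite{SY1} in dimension three and to Witten \cite{W} for spin manifolds. For higher dimensions, see \cite{SY2} and the references in \cite{CV}. Its hypothesis is a statement about infinitesimal balls, because
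\begin{equation} \label{smallball} \Vol B(x,r) = \omega r^n \Big( 1 - \frac{\Scal(x)}{6(n+2)} r^2 + O(r^3) \Big). \end{equation}
We show that the balls of any one radius can be used in place of the infinitesimal ones.

\begin{thm} \label{main} Let $(M^n,g)$ be asymptotically flat, and let $R>0$. Suppose that $\Vol B(x,R) \le \omega R^n$ for all $x \in M$. Then either every end of $M$ has positive mass, or $M$ is isometric to $\RR^n$.
\end{thm}

The hypothesis does not see what happens at scales far below $R$. It allows very negative scalar curvature, and it puts no restriction on the topology of the compact part of $M$. We give examples in Section 5. The following special case already uses the equality statement.

\begin{corollary} Let $g$ be a non-flat metric on $\RR^n$, $n \ge 3$, which is Euclidean outside a compact set. Then for each $R>0$, some $R$-ball of $g$ has volume greater than $\omega R^n$.
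\end{corollary}

\begin{proof} The metric is asymptotically flat and has mass zero, so it must violate the hypothesis of Theorem \ref{main} for each $R$. \end{proof}

There is a companion theorem for closed manifolds. Following Gromov and Lawson \cite{GL}, but without a spin condition, we call a closed $n$-manifold enlargeable if for each $\epsilon>0$, some oriented Riemannian cover has a smooth $\epsilon$-Lipschitz map to the unit $n$-sphere which is constant outside a compact set and has non-zero degree. Tori and non-positively curved manifolds are enlargeable, and so is any closed manifold which maps to one of these with non-zero degree.

\begin{thm} \label{closed} Let $(M^n,g)$ be a closed enlargeable manifold, $n \ge 2$, and let $R>0$. If all $R$-balls in the universal cover of $M$ have volume at most $\omega R^n$, then $g$ is flat.
\end{thm}

In particular, the $R$-balls in the universal cover cannot all have volume strictly less than $\omega R^n$. For tori, this weaker statement is the generalized Geroch conjecture of Gromov and Guth (\cite{Gr1}, \cite{Gu1}). The closest earlier work is by Chodosh and Vikman \cite{CV}, who proved that conjecture for $n=2$, together with its equality case, using the uniformization theorem. Our main concern is the case of equality. We will deduce Theorem \ref{main} from a form of it which tolerates small errors.

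\subsection{Isoperimetric weights and a shrinking lemma}

By scaling, we take $R=1$ from now on. We write
$$ V(x) = \Vol B(x,1), \qquad q = \frac{n}{n-1}, \qquad c = n \omega^{1/n}. $$
A function $w \ge 0$ in $L^q_{\loc}$ on a complete Riemannian manifold is an {\it isoperimetric weight} if
\begin{equation} \label{iso} \int |\nabla h| \, w \ge c \, \| h w \|_q \end{equation}
for all compactly supported Lipschitz functions $h \ge 0$. This is the sharp Euclidean Sobolev inequality for the possibly singular metric $w^{2/(n-1)} g$.

Let $\hat M \to M$ be a regular cover of a closed Riemannian manifold. We call the cover {\it large} if for each $L>0$ there are an intermediate cover $\hat M \to X \to M$, a smooth 1-Lipschitz map $f: X \to \RR^n$, and a relatively compact open set $\Omega \subset X$, so that $|f| > L$ on $\partial \Omega$ and $f|_\Omega$ has non-zero degree over $0$. The degree may be taken in $\ZZ$ or in $\ZZ_2$. The universal cover of an enlargeable manifold is large. Indeed, arrange that the map to $S^n$ takes infinity to the south pole. Let $\Omega$ be the preimage of the open northern hemisphere, and get $f$ by projecting to the equatorial plane and dilating by $1/\epsilon$.

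Our substitute for uniformization is the following.

\begin{lemma} \label{weight} (Weight lemma) If $\hat M \to M$ is large, then $\hat M$ has a non-zero isoperimetric weight which is invariant under the deck group.
\end{lemma}

If $w$ is constant, then (\ref{iso}) gives a differential inequality for the volumes of balls, and $V \ge \omega$ follows at once. In general we have no control of $w$. The main step of the paper is to show that $w$ must be almost constant if the bound $V \le \omega$ almost holds. We measure the failure of this bound on $\hat M$ by the {\it excess}
$$ e(x) = \sup_{d(x,y) \le 1} \Big( 1 - \frac{\omega}{V(y)} \Big)_+ . $$
We identify invariant functions on $\hat M$, such as $e$, with functions on $M$.

\begin{lemma} \label{shrink} (Shrinking lemma) Let $\hat M_j \to M_j$ be a sequence of regular covers of closed Riemannian $n$-manifolds, $n \ge 2$, with invariant isoperimetric weights $w_j \le 1$. Suppose that the excesses obey
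$$ \sup e_j \to 0, \qquad \int_{M_j} e_j \to 0. $$
Let $N$ be a complete Riemannian $n$-manifold, exhausted by increasing open sets $U_j$ with isometric embeddings $U_j \subset \hat M_j$. Suppose that each compact subset of $N$ projects to $M_j$ with multiplicity bounded independently of $j$. Then a subsequence of the $w_j$ converges in $L^1_{\loc}(N)$ to a constant.
\end{lemma}

The name comes from the proof. We start with a weighted family of unit balls, shrink them, and apply (\ref{iso}) to every set that appears along the way. The speed of the shrinking at a point $x$ is a concave function of the total weight of the sets containing $x$. So the sets do not stay round, and at a given moment they may have too much perimeter. Because of the concavity, this extra perimeter has non-positive integral over time. That is why the sharp constant survives.

\subsection{Background on volumes of balls and scalar curvature}

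Gromov \cite{Gr1} conjectured that a complete manifold which is large in a suitable sense contains balls of at least Euclidean volume. Burago and Ivanov \cite{BI} proved the limiting case $R \to \infty$ for tori. Guth proved the conjecture up to a dimensional constant in \cite{Gu2}, and then strengthened his result as follows.

\begin{thm} \label{guth} (Guth, \cite{Gu3}) For a suitable $\epsilon_n>0$, a closed Riemannian $n$-manifold with $V \le \epsilon_n$ has Uryson $(n-1)$-width at most 1.
\end{thm}

This theorem was extended to metric spaces in \cite{LLNR}, given a short proof in \cite{P}, and given much better constants in \cite{N}. It is the large-scale counterpart of width bounds for positive scalar curvature, which have recently been obtained in higher dimensions in \cite{O}. Estimates of this kind cannot detect mass. Far out in an asymptotically flat end, $V(x)$ tends to $\omega$, so an argument which loses any constant factor says nothing about the end.

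We borrow several ideas. The proof of Lemma \ref{weight} combines the barycenter method of Besson, Courtois and Gallot \cite{BCG} with Gromov's transport proof of the isoperimetric inequality \cite{Gr2}, in the form which uses Brenier's map (see \cite{CNV}). The idea of closing up an end of negative mass into a torus is due to Lohkamp \cite{L}. Cutting off an end and repairing its scalar curvature with a conformal factor goes back to Schoen and Yau. In Section 3, the weights of the sets evolve by a continuous version of the familiar multiplicative weights rule.

We do not obtain the sharp constant in Theorem \ref{guth} itself, or Gromov's conjecture for all large manifolds. We explain the obstacle in Section 6.

\subsection{Outline of the paper}

Section 1 deduces the two theorems from Lemmas \ref{weight} and \ref{shrink} and a lemma about closing up ends. These three lemmas are proved in Sections 2, 3 and 4. Section 5 contains examples and Section 6 contains questions. The appendix estimates the volume of a nearly flat unit ball.

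\section{The proof of the main theorems}

We begin with two consequences of inequality (\ref{iso}).

\begin{lemma} \label{sub} Let $w$ be an isoperimetric weight on a complete manifold.

1. For almost every $x$, we have $w(x) \le C \int_{B(x,1)} w$, where $C$ depends only on $n$ and a lower bound for the Ricci curvature on $B(x,1)$.

2. In the sense of distributions, $\Delta w \ge \frac12 \Scal \cdot\, w$. In particular $\Delta w$ is a Radon measure, and so $w \in W^{1,1}_{\loc}$.
\end{lemma}

\begin{proof} Let $I(r) = \int_{B(x,r)} w$. Apply (\ref{iso}) to a function of $d(x,\cdot)$ which falls linearly from 1 to 0 on $[r, r+s]$, and let $s \to 0$. With H\"older's inequality, this gives
\begin{equation} \label{ode} I'(r) \ge c \, \| w \|_{L^q(B(x,r))} \ge c \, I(r) \Vol B(x,r)^{-1/n} \end{equation}
for almost every $r$. The function $I$ is non-decreasing, so we may integrate. At a Lebesgue point $x$ of $w$, we get
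\begin{equation} \label{mean} \int_{B(x,r)} w \ge \omega r^n w(x) \exp \int_0^r \Big( c \Vol B(x,s)^{-1/n} - \frac ns \Big) ds. \end{equation}
Part 1 follows from Bishop's inequality.

Put $a = \Scal / (6(n+2))$. By (\ref{smallball}), the exponential in (\ref{mean}) equals $1 + a r^2/2 + O(r^3)$. For a smooth compactly supported function $\zeta \ge 0$, we also have
$$ \int_{B(x,r)} \zeta = \omega r^n \Big( \zeta + \frac{r^2 \Delta \zeta}{2(n+2)} - a r^2 \zeta + O(r^3) \Big)(x). $$
Multiply (\ref{mean}) by $\zeta(x)$, integrate in $x$, and exchange the order of integration on the left. The terms of order $r^{n+2}$ give $\int w \Delta \zeta \ge 3(n+2) \int a w \zeta$, which is Part 2. \end{proof}

\begin{lemma} \label{flat} Let $N$ be a complete manifold with $V \le \omega$. If a positive constant is an isoperimetric weight on $N$, then $N$ is flat.
\end{lemma}

\begin{proof} By (\ref{ode}), the function $\Vol B(x,r)^{1/n} - \omega^{1/n} r$ is non-decreasing. It is zero at $r=0$ and non-positive at $r=1$. Hence $\Vol B(x,r) = \omega r^n$ for all $r \le 1$.

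By (\ref{iso}), every smooth bounded domain $A$ obeys $\Vol_{n-1} (\partial A) \ge c \Vol(A)^{1/q}$. We have just seen that small geodesic balls give equality. Taking a first variation, we find that every small geodesic sphere of radius $r$ has constant mean curvature $H = (n-1)/r$. In the direction $\theta$, the shape operator of this sphere is
$$ \mathrm{II} = \frac1r \mathrm{Id} - \frac r3 \Rm(\cdot, \theta)\theta + O(r^2). $$
Taking the trace shows that $\Ric = 0$. Now the Riccati equation gives $|\mathrm{II}|^2 = - \partial_r H = H^2/(n-1)$. So $\mathrm{II} = \mathrm{Id}/r$, and hence $\Rm = 0$. \end{proof}

\begin{proof}[Proof of Theorem \ref{closed}] By Lemma \ref{weight}, the universal cover $\hat M$ has a non-zero invariant isoperimetric weight $w$. It is bounded by Lemma \ref{sub}, so we may assume that $w \le 1$. The excess vanishes. We apply Lemma \ref{shrink} to the constant sequence, with $N = \hat M$, and conclude that $w$ is constant. By Lemma \ref{flat}, $\hat M$ is flat. \end{proof}

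To treat an asymptotically flat manifold, we approximate it by closed ones. We let $U_L$ be what remains of $M$ when the region $|x| \ge \log L$ is removed from each end. We write $\Scal_- = \max(-\Scal, 0)$.

\begin{lemma} \label{closing} (Closing lemma) Let $M$ be asymptotically flat with $V \le \omega$, and suppose that some end has mass $m \le 0$. Then for all sufficiently big $L$, there is a closed Riemannian manifold $M_L$ with a large regular cover $\hat M_L \to M_L$, so that the following holds. The constant $C$ and the compact set $K \subset M$ do not depend on $L$.

1. $M_L$ contains an isometric copy of $U_L$, which lifts to $\hat M_L$. The covering map is injective on unit balls.

2. $\Ric \ge -C$ on $M_L$, and $\int_{M_L \setminus U_L} \Scal_- \to 0$ as $L \to \infty$.

3. The excess of $\hat M_L$ obeys $\sup e_L \to 0$ and $\int_{M_L} e_L \to 0$.

4. $M_L \setminus K$ has one component for each end of $M$. Each component is $C$-bilipschitz to the complement of a unit ball in either a cubical flat torus or a round sphere, of diameter comparable to $L$.
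\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}] Suppose that some end has mass $m \le 0$. We have to show that $M = \RR^n$. Let $M_L$ be given by the closing lemma. By Lemmas \ref{weight} and \ref{sub}, $\hat M_L$ has an invariant isoperimetric weight $w_L$ with $\| w_L \|_\infty = 1$. We apply the shrinking lemma with $N=M$. Along some sequence $L \to \infty$, the weights $w_L$ converge in $L^1_{\loc}(M)$ to a constant $a$. Passing to the limit in (\ref{iso}), we see that $a$ is an isoperimetric weight on $M$.

We claim that $a > 0$. Suppose instead that $a=0$. Let $P_t$ be the heat semigroup of $M_L$. We test Part 2 of Lemma \ref{sub} against the smooth function $P_{2t} w_L$, which takes values in $[0,1]$. This gives $\int |\nabla P_t w_L|^2 \le \frac12 \int \Scal_- w_L$. Letting $t \to 0$, we get
$$ \int_{M_L} |\nabla w_L|^2 \le \frac12 \int_{M_L} \Scal_- w_L . $$
The right side tends to zero. For the part over $U_L$, this is because $\Scal$ is integrable on $M$ and $w_L \to 0$ locally. For the rest, it is Property 2.

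Let $E_L$ be a component of $M_L \setminus K$. There is a number $a_L$ so that
$$ \| w_L - a_L \|_{L^{2n/(n-2)}(E_L)} \le C \| \nabla w_L \|_{L^2(E_L)}, $$
with $C$ independent of $L$. To see this, use Property 4, extend the function across the missing unit ball, and recall that this Sobolev-Poincar\'e inequality on a torus or a sphere is invariant under scaling. Now $E_L$ contains a fixed open subset of $M$, on which $w_L \to 0$. Therefore $a_L \to 0$. Since also $w_L \to 0$ on $K$, the norm of $w_L$ in $L^{2n/(n-2)}(M_L)$ tends to zero. By Part 1 of Lemma \ref{sub} and Properties 1 and 2, $\| w_L \|_\infty \to 0$. This contradiction proves the claim.

By Lemma \ref{flat}, $M$ is flat. It is complete and has Euclidean volume growth, so it is $\RR^n$. \end{proof}

\section{The construction of an isoperimetric weight}

In this section we prove Lemma \ref{weight}. We use the following theorem of Brenier \cite{Br} and Caffarelli \cite{C}; see also Chapters 2 and 4 of \cite{V}.

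\newtheorem*{bc}{Brenier-Caffarelli theorem}
\begin{bc} Let $Q \subset \RR^n$ be an open ball, and let $\rho$ be a probability density on $Q$ which is smooth and positive on $\bar Q$. There is a convex function $\psi$ on $Q$, unique up to a constant, so that $T = \nabla \psi$ pushes $\rho$ forward to the uniform probability measure on the unit ball. The function $\psi$ is smooth in $Q$, with $|T| \le 1$ and $\det DT = \omega \rho$.
\end{bc}

If a sequence of such densities converges uniformly to another one, then the maps $T$ converge locally uniformly. Indeed, the normalized potentials are 1-Lipschitz and convex, any limit of them is the potential of the limiting density by uniqueness, and convergence of smooth convex functions to a smooth limit implies locally uniform convergence of the gradients.

\vskip5pt

{\it Step 1. Duality.} Let $\Gamma$ be the deck group of $\hat M$. A {\it test pair} consists of compactly supported functions $h, \phi \ge 0$, with $h$ smooth, $\phi$ continuous, and $\int \phi^n = 1$. A test pair on $\hat M$ gives a continuous function
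$$ \sum_{\gamma \in \Gamma} ( |\nabla h| - c h \phi ) \circ \gamma $$
on $M$. Let $\mathcal C$ be the convex cone generated by these functions. We will show that no member of $\mathcal C$ is negative everywhere.

Given this, the Hahn-Banach theorem provides a probability measure on $M$ which is non-negative on $\mathcal C$. Its lift $\mu$ obeys $\int |\nabla h| \, d\mu \ge c \int h \phi \, d \mu$ for all test pairs. By the duality of $L^n$ and $L^q$, the measure $\mu$ has a density $w \in L^q_{\loc}$, and (\ref{iso}) holds for smooth $h$. It extends to Lipschitz $h$ by mollification.

So suppose that some member of $\mathcal C$ is negative everywhere. Since $M$ is compact, we get a locally finite $\Gamma$-invariant family of test pairs $(h_i, \phi_i)$ and constants $\lambda, L > 0$ with
\begin{equation} \label{cert} \sum_i |\nabla h_i| + 2 n \lambda \le c \sum_i h_i \phi_i, \qquad \sum_i h_i \le \lambda L. \end{equation}
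Choose $X$, $f$ and $\Omega$ for this $L$, as in the definition of a large cover. Write $X = \hat M / \Gamma'$. We replace each $\Gamma'$-orbit of test pairs by the single test pair $\big(\sum h_i, (\sum \phi_i^n)^{1/n}\big)$ on $X$. The inequalities (\ref{cert}) still hold. We keep only the finitely many pairs for which $\supp h_i$ meets $\bar \Omega$. The first inequality in (\ref{cert}) remains true on $\Omega$, and the second remains true on $X$.

\vskip5pt

{\it Step 2. A barycenter map.} Let $\Omega' \subset X$ be a compact set containing $\Omega$ and the supports of all the $\phi_i$. Let $\mathcal U$ be the set of continuous maps $u: \Omega' \to \RR^n$ with $|u-f| \le L$. Let $Q$ be a ball containing the $(L+3)$-neighborhood of $f(\Omega')$. Fix $\epsilon > 0$, and let $G_\epsilon$ be the Gaussian probability density on $\RR^n$ with covariance $\epsilon \,\mathrm{Id}$.

Given $u \in \mathcal U$, put
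$$ \rho_i = G_\epsilon * u_* (\phi_i^n \, d\!\Vol). $$
Let $T_i = \nabla \psi_i$ be the Brenier map of the normalized restriction of $\rho_i$ to $Q$. Since $\int_Q \rho_i \le 1$, we have $\det DT_i \ge \omega \rho_i$. For $x$ within distance 1 of $\Omega'$, we define $z(x)$ by the equation
\begin{equation} \label{bary} \sum_i h_i(x) T_i(z) + \lambda (z - f(x)) = 0. \end{equation}
The left side is the gradient of a strictly convex function of $z$, and it points outward on the sphere $|z - f(x)| = L+1$. So there is a unique solution, and it obeys $|z - f(x)| \le L$. By the implicit function theorem $z$ is smooth, and
\begin{equation} \label{dbary} \Big( \sum_i h_i \, DT_i(z) + \lambda \,\mathrm{Id} \Big) dz = \lambda \, df - \sum_i T_i(z) \otimes dh_i . \end{equation}
The matrix in parentheses is symmetric and at least $\lambda \,\mathrm{Id}$. Hence $|dz|$ is bounded independently of $u$ and $\epsilon$. Thus $u \mapsto z$ is a continuous map from the closed convex set $\mathcal U$ into a compact subset of $\mathcal U$. By Schauder's theorem it has a fixed point $u_\epsilon$.

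Let $J_\epsilon = |\det du_\epsilon|$. For any $n \times n$ matrix $A$, the number $n |\det A|^{1/n}$ is at most the sum of the singular values of $A$. For the right side of (\ref{dbary}), this sum is at most $n \lambda + \sum |\nabla h_i|$. On the left side we use Minkowski's inequality, which says that $\det^{1/n}$ is superadditive on positive semidefinite matrices. Together with (\ref{cert}), this gives
\begin{equation} \label{jac} c \sum_i h_i \, \big( \rho_i(u_\epsilon) J_\epsilon \big)^{1/n} \le n \lambda + \sum_i |\nabla h_i| \le c \sum_i h_i \phi_i - n \lambda \quad \textrm{on } \Omega. \end{equation}

\vskip5pt

{\it Step 3. Removing the Gaussian.} Without the convolution, the change of variables formula would give $\rho_i(u) J \ge \phi_i^n$ at regular points, contradicting (\ref{jac}). We now make this precise.

Along a sequence $\epsilon \to 0$, the maps $u_\epsilon$ converge uniformly to a map $u$ which is locally Lipschitz on $\Omega$. Since $|u-f| \le L < |f|$ on $\partial \Omega$, the image $u(\Omega)$ contains a neighborhood of $0$. By the area formula, there is a point $x_0 \in \Omega$ where $u$ is differentiable and $du$ is invertible.

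Let $B_r = B(x_0,r)$, and put $\sigma_\epsilon = G_\epsilon * (u_\epsilon)_* (\Vol|_{B_r})$. Then $\rho_i \ge (\inf_{B_r} \phi_i)^n \sigma_\epsilon$. The functions $h_i$ and $\phi_i$ are continuous, so (\ref{jac}) gives a number $\theta>0$ with
$$ \sigma_\epsilon(u_\epsilon) J_\epsilon \le 1 - \theta \quad \textrm{on } B_r, $$
for all $\epsilon$ and all small $r$. Choose $s \in (0,1/2)$ with $(1-2s)^n > 1 - \theta$. Let $E$ be the open ellipsoid $\{ u(x_0) + du_{x_0}(\xi) : |\xi| < (1-s) r \}$. If $r$ is small, then $u(B_{(1-2s)r}) \subset E$, the set $u(\partial B_r)$ misses $\bar E$, and $u|_{B_r}$ has degree $\pm 1$ over $E$. Hence $E \subset u_\epsilon(B_r)$ for small $\epsilon$, and the area formula gives
$$ \int_E \sigma_\epsilon \le \int_{B_r} \sigma_\epsilon(u_\epsilon) J_\epsilon \le (1 - \theta) \Vol B_r. $$
As $\epsilon \to 0$, the measures $\sigma_\epsilon$ converge weakly to $u_* (\Vol|_{B_r})$. Since $E$ is open, we conclude that $\Vol B_{(1-2s)r} \le (1-\theta) \Vol B_r$. This is false for small $r$, and Lemma \ref{weight} is proved.

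\section{Proof of the shrinking lemma}

We first work with a single cover $\hat M \to M$ and a single invariant isoperimetric weight $w \le 1$. Put
$$ \alpha = \frac{1}{n+1}, \qquad W = \omega^{1/n} w^{1 + 1/n}, \qquad A = \int_M W. $$

We will keep track of the slack in two elementary inequalities. For a function $v \ge 0$, define
$$ Y(v) = \frac v \omega + n W - (n+1) w v^\alpha. $$
By the inequality of arithmetic and geometric means, $Y(v) \ge 0$, with equality exactly where $v = (\omega w)^{1+1/n}$. Since $w \le 1$, we also have
\begin{equation} \label{coercive} v/\omega \le 2 Y(v) + C_n. \end{equation}

Next, let $v$ be positive and continuous, and let $h: \hat M \to [0,1]$ be Lipschitz with compact support. Define $\phi = (h w v^{\alpha-1})^{1/n}$ and
\begin{equation} \label{kz} k = \omega^{1/n} \int h w \phi = \int h^{1+1/n} v^{-\alpha} W, \qquad Z = \int \phi^n = \int h w v^{\alpha - 1}, \end{equation}
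$$ D = c \| h w \|_q + k Z - (n+1) k . $$
If $Z=0$ then $D = 0$. Otherwise
\begin{equation} \label{split} D = n \big( \omega^{1/n} \| hw \|_q - k Z^{-1/n} \big) + k \big( n Z^{-1/n} + Z - n - 1 \big). \end{equation}
The first term is non-negative by H\"older's inequality, and the second by the inequality of means. So $D \ge 0$.

\subsection{The flow}

Choose a finite $\mu$-dense set $y_1, \dots, y_S$ in $M$. We will call its preimage in $\hat M$ the net. Sums over $y$ run over the net, and sums over $i$ run over one lift of each $y_i$. Fix a smooth non-decreasing function $\chi$, equal to 0 on $(-\infty,0]$ and to 1 on $[1,\infty)$, with $\chi(1-\chi) \le C_0 \chi'$. Let $\epsilon, \eta > 0$.

The unknowns are a function $r(x,t)$ on $M$ and positive numbers $b_1(t), \dots, b_S(t)$. We put $b_y = b_i$ if $y$ lies over $y_i$, and we define
$$ h_y(x,t) = \chi \Big( \frac{r(x,t) - d(x,y)}{\eta} \Big), \qquad v = \epsilon + \sum_y b_y h_y . $$
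Thus $h_y$ is a smoothed indicator function of the set $\{x : d(x,y) < r(x,t) \}$, and $v$ is an invariant function. Let $k_y, Z_y, D_y$ be the numbers defined above for the pair $(h_y, v)$. The flow is
\begin{equation} \label{flow} \partial_t r = - v^{1 - \alpha}, \qquad \partial_t b_i = - k_i b_i, \qquad r(x,0) = 1. \end{equation}
This is a locally Lipschitz differential equation in $C(M) \times (0,\infty)^S$. Both $r$ and $b_i$ are non-increasing in $t$, and hence so is $v$. Since $v \ge \epsilon$, the solution exists for all $t \ge 0$ and depends continuously on $b(0)$. We write $v_0 = v(\cdot,0)$.

Once $b(t)$ is known, $r(x,\cdot)$ solves a scalar equation which depends smoothly on the parameters $d(x,y)$. Locally only finitely many of these parameters occur. So $r$ is Lipschitz in $x$, and we may differentiate (\ref{flow}) in $x$ at every point where all the functions $d(\cdot,y)$ are differentiable. Almost every point has this property.

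\begin{lemma} \label{perim} For every $T>0$ and almost every $x$,
$$ \int_0^T \sum_y b_y \big( |\nabla h_y| + k_y h_y v^{\alpha-1} \big) dt \le (n+1) v_0^\alpha . $$
\end{lemma}

\begin{proof} Let $\chi_y' = \eta^{-1} \chi'\big( (r - d(\cdot,y))/\eta \big)$, and let $\Sigma = \sum_y b_y \chi_y'$. By (\ref{flow}), we have $\partial_t v = - v^{1-\alpha} \Sigma - \sum_y b_y k_y h_y$. In other words,
\begin{equation} \label{vdot} \Sigma + \sum_y b_y k_y h_y v^{\alpha-1} = - (n+1) \, \partial_t (v^\alpha). \end{equation}
It remains to compare $\Sigma$ with $\sum_y b_y |\nabla h_y|$. For any vector $\xi$ and any unit vector $\nu$,
$$ |\xi - \nu| \le \tfrac12 \big( 1 + |\xi - \nu|^2 \big) = 1 + \langle \xi - \nu, \xi \rangle - \tfrac12 |\xi|^2 . $$
We have $\nabla h_y = \chi'_y \, (\nabla r - \nabla d(\cdot,y))$. Taking $\xi = \nabla r$ and $\nu = \nabla d(\cdot,y)$, and summing over $y$, we get
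$$ \sum_y b_y |\nabla h_y| \le \Sigma + \langle \nabla v, \nabla r \rangle . $$
Differentiating (\ref{flow}) gives $\partial_t \nabla r = - (1-\alpha) v^{-\alpha} \nabla v$. Also $\nabla r = 0$ at time zero. Therefore
\begin{align*} 2(1-\alpha) \int_0^T \langle \nabla v, \nabla r \rangle \, dt &= - \int_0^T v^\alpha \, \partial_t |\nabla r|^2 \, dt \\ &= - v^\alpha |\nabla r|^2 \Big|_{t=T} + \int_0^T |\nabla r|^2 \, \partial_t (v^\alpha) \, dt . \end{align*}
Both terms are non-positive, because $v$ is non-increasing in $t$. The lemma follows by integrating (\ref{vdot}). \end{proof}

Let $a_i = b_i(0) - b_i(T) = \int_0^T b_i k_i \, dt$ be the weight lost by the $i^{th}$ set. We multiply Lemma \ref{perim} by $w$ and integrate over $M$, unfolding the sum over each orbit into an integral over $\hat M$. By (\ref{iso}) and the definition of $D$,
\begin{equation} \label{budget} \int_0^T \sum_i b_i D_i \, dt + (n+1) \sum_i a_i \le (n+1) \int_M w v_0^\alpha . \end{equation}

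\subsection{Choosing the initial weights}

We want the weights to be just big enough to shrink all the sets nearly to points.

\begin{lemma} \label{slack} For any $\theta>0$, we can choose the net, the numbers $\epsilon, \eta < \theta$, the time $T \ge 1$ and the initial weights so that
$$ \int_M Y(v_0) + \int_0^T \sum_i b_i D_i \, dt \le \theta + \frac1\omega \int_M e \, v_0 . $$
\end{lemma}

\begin{proof} By (\ref{kz}), for any initial weights,
\begin{equation} \label{lost} \sum_i a_i = \int_M W \int_0^T v^{-\alpha} \sum_y b_y h_y^{1+1/n} \, dt . \end{equation}
The inner integrand is at most $v^{1-\alpha} = - \partial_t r$, and it vanishes once $r \le 0$. Hence $\sum a_i \le A$.

Let $0 < \beta < 1$, and put $T = \beta^{\alpha-1}$. Given a point $a'$ in the simplex $\{ a'_i \ge 0, \ \sum a'_i \le A \}$, run the flow with $b_i(0) = \beta + a_i'$. The resulting vector $a$ lies in the same simplex and depends continuously on $a'$. By Brouwer's theorem we can arrange that $a = a'$. Then
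$$ b_i(0) = \beta + a_i, \qquad b_i(T) = \beta . $$

Assume that $\eta \le \mu$. We claim that $r(x,T) \le 2 \mu$ for all $x$. If not, then some $h_y(x,t)$ equals 1 for all $t \le T$. Then $v(x,t) \ge \beta$, and so $r(x,T) \le 1 - T \beta^{1-\alpha} = 0$, which is a contradiction.

By our choice of $\chi$, we have $\sum_y b_y h_y^{1+1/n} \ge \sum_y b_y h_y^2 \ge v - \epsilon - C_0 \eta \Sigma$. By (\ref{vdot}), $\int_0^T \Sigma \, dt \le (n+1) v_0^\alpha$. So the inner integral in (\ref{lost}) is at least
$$ 1 - 2 \mu - \epsilon^{1-\alpha} T - (n+1) C_0 \, \eta \, \epsilon^{-\alpha} v_0^\alpha . $$
Here $v_0$ is bounded independently of $\eta$, because $\sum b_i(0) \le A + S \beta$. We choose first $\mu$, then $\beta$, then $\epsilon$, and then $\eta$ sufficiently small. In this way we can arrange that
\begin{equation} \label{errors} n \Big( A - \sum_i a_i \Big) + S \beta + \frac{\epsilon}{\omega} \Vol M \le \theta. \end{equation}

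Finally we use the volumes of balls. At time zero we have $\int h_y \le V(y)$, and so
$$ \int h_y \le \omega + \Big( 1 - \frac{\omega}{V(y)} \Big) \int h_y \le \omega + \int e \, h_y . $$
Multiplying by $b_i(0)$ and summing gives
$$ \int_M v_0 \le \epsilon \Vol M + \omega \Big( S \beta + \sum_i a_i \Big) + \int_M e \, v_0 . $$
On the other hand, (\ref{budget}) can be rewritten as
$$ \int_M Y(v_0) + \int_0^T \sum_i b_i D_i \, dt \le \frac1\omega \int_M v_0 + n A - (n+1) \sum_i a_i . $$
The last two inequalities and (\ref{errors}) prove the lemma. \end{proof}

\subsection{The case of equality}

We now prove Lemma \ref{shrink}. Apply Lemma \ref{slack} to $M_j$ and $w_j$, with $\theta = 1/j$. We write $v^j_t$ for the function $v(\cdot,t)$, and $b^j_t$ for the measure $\sum_y b_y(t) \delta_y$ on $\hat M_j$. By (\ref{coercive}),
$$ \frac1\omega \int_{M_j} e_j v^j_0 \le 2 (\sup e_j) \int_{M_j} Y(v_0^j) + C_n \int_{M_j} e_j . $$
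The first term can be absorbed in the left side of Lemma \ref{slack}, so that left side tends to zero. Since $T \ge 1$, there are times $t_j \to 0$ with
\begin{equation} \label{tozero} \int_{M_j} Y(v^j_0) \to 0, \qquad \sum_i b_i(t_j) D_i(t_j) \to 0. \end{equation}

From here on we work on compact subsets of $N$, and we pass to subsequences freely. For large $j$, the unit balls centered in such a set are the same in $N$ as in $\hat M_j$. By the bound on multiplicities, the limits (\ref{tozero}) also hold when the integral and the sum are taken over a compact subset of $N$.

\vskip5pt

{\it The limit.} By (\ref{coercive}), the functions $v_0^j$ are bounded in $L^1_{\loc}$. At time zero $h_y = 1$ on $B(y,1/2)$, so the measures $b_0^j$ are locally bounded. It follows that $v^j_t \le v^j_0$ is locally uniformly bounded. By (\ref{flow}), $r(\cdot,t_j) \to 1$ locally uniformly. If $K$ is compact and $K'$ is its 1-neighborhood, then (\ref{kz}) gives
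$$ \sum_{y \in K} b_y k_y \le \int_{K'} v^{1-\alpha} W \le C(K). $$
So the weight lost in $K$ up to time $t_j$ tends to zero. Therefore $b^j_0$ and $b^j_{t_j}$ converge weakly to the same Radon measure $b$ on $N$.

Metric spheres in $N$ have volume zero, so the indicator function of $B(y,s)$ depends continuously on $(y,s)$ as an element of $L^1$. At the times $0$ and $t_j$, the function $h_y$ lies between the indicator functions of $B(y, 1 - o(1))$ and $B(y,1)$, locally uniformly in $y$. Hence both $v_0^j$ and $v^j_{t_j}$ converge in $L^1_{\loc}$ to the function
$$ v(x) = b (B(x,1)), $$
where the ball is open. We may assume that they converge almost everywhere, and that $Y(v_0^j) \to 0$ almost everywhere. By the equality case for $Y$, the weights $w_j$ converge almost everywhere, and hence in $L^1_{\loc}$, to the function $w$ defined by
\begin{equation} \label{vw} v = (\omega w)^{1 + 1/n}. \end{equation}
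This $w$ is an isoperimetric weight on $N$. We have to show that it is constant.

\vskip5pt

{\it The limit is constant on balls.} Let $y \in \supp b$, and put $B = B(y,1)$. Then $v>0$ on $B$, and so $w>0$ on $B$. Each neighborhood of $y$ has $b^j_{t_j}$-measure bounded below for large $j$. So by (\ref{tozero}) there are net points $y^j \to y$ with $D_{y^j}(t_j) \to 0$. Let $h^j, \phi^j, k^j, Z^j$ be the quantities which belong to $y^j$ at time $t_j$. Almost everywhere, $h^j \to 1_B$. By (\ref{vw}) we have $w v^{\alpha-1} = 1/\omega$ on $B$, and so $\phi^j \to \omega^{-1/n} 1_B$ almost everywhere.

By Fatou's lemma, $\liminf k^j \ge \int_B w > 0$. Both terms in (\ref{split}) tend to zero, and the second one forces $Z^j \to 1$. Using Fatou's lemma again, we see that $\Vol B \le \omega$. Moreover the functions $\phi^j$ are bounded in $L^n$, so they are uniformly integrable, and $k^j \to \int_B w$. Now the first term in (\ref{split}) gives
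$$ \int_B w = \omega^{1/n} \| w \|_{L^q(B)} \ge (\Vol B)^{1/n} \| w \|_{L^q(B)} . $$
This is the equality case of H\"older's inequality. So $w$ is almost everywhere constant on $B$.

Let $O$ be the union of the balls $B(y,1)$ with $y \in \supp b$. We have shown that $w$ is locally constant on the open set $O$. By (\ref{vw}), $w$ vanishes outside $O$. By Lemma \ref{sub}, $w \in W^{1,1}_{\loc}$, and the gradient of a Sobolev function vanishes almost everywhere on its zero set. Hence $\nabla w = 0$ almost everywhere. Since $N$ is connected, $w$ is constant, and Lemma \ref{shrink} is proved.

\section{Proof of the closing lemma}

In a region which is nearly flat, an average of the scalar curvature controls the volume of the unit ball. We prove the following estimate in the appendix.

\begin{lemma} \label{nearflat} There are constants $\epsilon_0, C>0$ and a function $\kappa \ge 0$ on the Euclidean unit ball with $0 < \int \kappa < \infty$, all depending only on $n$, with the following property. If $|\nabla^k \Rm| \le \epsilon \le \epsilon_0$ on $B(x,1)$ for $k=0,1,2$, then
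$$ V(x) \le \omega - \int_{|z|<1} \kappa(z) \Scal(\exp_x z) \, dz + C \epsilon^2 . $$
\end{lemma}

Let $g_0$ be the Euclidean metric, and write $g = g_0 + \gamma$ on each end. For any small symmetric tensor $\gamma$,
\begin{equation} \label{linear} \Scal(g_0 + \gamma) = \mathcal S(\gamma) + O\big( |\gamma| |\partial^2 \gamma| + |\partial \gamma|^2 \big), \qquad \mathcal S(\gamma) = \sum_{i,j} \partial_i ( \partial_j \gamma_{ij} - \partial_i \gamma_{jj} ). \end{equation}
Decreasing $p$ if necessary, we assume that $n < p \le 2 \tau + 2$. Then $\mathcal S(\gamma) = O(|x|^{-p})$. Fix a smooth function $\zeta : \RR^n \to [0,1]$ which equals 1 for $|x| \le 1$ and 0 for $|x| \ge 2$. Put $\zeta_s(x) = \zeta(x/s)$ and $\ell = \log L$. All constants below are independent of $L$.

\vskip5pt

{\it The end with $m \le 0$ becomes a torus.} Let $\mathbb T = \RR^n / (10 L \ZZ)^n$, and let $|x|$ denote the distance to the origin in $\mathbb T$. The function
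$$ \sigma = \mathcal S(\zeta_L \gamma) - \zeta_L \mathcal S(\gamma) $$
is supported in the annulus $L \le |x| \le 2L$. It involves at most one derivative of $\gamma$, and so $\partial^k \sigma = O(L^{-\tau-2-k})$ for $k \le 3$. By the divergence theorem and the definition of mass,
$$ \int \sigma = - 2 (n-1) n \omega \, m + O(L^{n-p}). $$
Since $m \le 0$, the mean value $\bar \sigma$ of $\sigma$ on $\mathbb T$ obeys $\bar \sigma \ge - C L^{-p}$. This is the only place where we use the sign of the mass.

Let $\psi$ be the solution with mean zero of the flat Poisson equation $(n-1) \Delta \psi = \sigma - \bar \sigma$ on $\mathbb T$. By scaling and the Schauder estimates, $\partial^k \psi = O(L^{-\tau-k})$ for $k \le 4$. We replace the end by the corresponding part of $\mathbb T$, with the metric
$$ g_L = g_0 + \gamma_L, \qquad \gamma_L = \zeta_L \gamma + (1 - \zeta_\ell) \psi g_0 . $$
It agrees with $g$ for $|x| \le \ell$, and $\partial^k \gamma_L = O(|x|^{-\tau-k})$ for $k \le 4$. Note that $\mathcal S(\psi g_0) = -(n-1) \Delta \psi$. So for $|x| \ge 2 \ell$ we have $\mathcal S(\gamma_L) = \zeta_L \mathcal S(\gamma) + \bar \sigma$. For $\ell \le |x| \le 2 \ell$ we have $\mathcal S(\gamma_L) = \mathcal S(\gamma) + O(L^{-\tau})$, and $L^{-\tau}$ is much smaller than $\ell^{-p}$. By (\ref{linear}), the metric $g_L$ obeys
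\begin{equation} \label{torus} \Scal \ge - C |x|^{-p}, \qquad |\nabla^k \Rm| \le C |x|^{-\tau-2} \quad (k \le 2). \end{equation}

\vskip5pt

{\it Every other end becomes a sphere.} On each remaining end we use the metric
$$ g_L = e^{2 \varphi} (g_0 + \zeta_L \gamma), \qquad \varphi = - (1 - \zeta_\ell) \log \big( 1 + |x|^2/L^2 \big). $$
It agrees with $g$ for $|x| \le \ell$. For $|x| \ge 2L$ it is the round metric of radius $L/2$, so we can close up the end by adding a point at infinity.

For $|x| \le 4L$ we have $\partial \varphi = O(|x| L^{-2})$, and $\partial^k \varphi = O(L^{-2})$ for $2 \le k \le 4$. For $2 \ell \le |x| \le 4L$, the formula for a conformal change gives
$$ \Scal(g_L) = e^{-2 \varphi} \Scal(g_0 + \zeta_L \gamma) + 4n(n-1) L^{-2} + O(L^{-2} |x|^{-\tau}). $$
The first term is $O(|x|^{-p} + L^{-\tau-2})$. For $\ell \le |x| \le 2\ell$, the scalar curvature is $O(|x|^{-p} + L^{-2})$, and $L^{-2}$ is much smaller than $\ell^{-p}$. So for $|x| \le 4L$ we get
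\begin{equation} \label{sphere} \Scal \ge L^{-2} - C |x|^{-p}, \qquad |\nabla^k \Rm| \le C \big( L^{-2} + |x|^{-\tau-2} \big) \quad (k \le 2). \end{equation}

\vskip5pt

{\it The four properties.} We have now defined a closed manifold $M_L$ containing $U_L$. Property 4 holds by construction. Property 2 follows from (\ref{torus}) and (\ref{sphere}), because $p>n$.

Fix a big radius $r_0$, independent of $L$. Define a map $M_L \to \mathbb T$ by $x \mapsto (1 - \zeta_{r_0}(x)) x$ on the torus end, and send the rest of $M_L$ to the origin. This map is $C$-Lipschitz and has degree one modulo 2. Let $\hat M_L$ be the pullback of the cover $\RR^n \to \mathbb T$. The lifted map $F: \hat M_L \to \RR^n$ is proper, $C$-Lipschitz and of degree one modulo 2. Taking $X = \hat M_L$ and $f = F/C$, we see that the cover is large. The set $U_L$ lifts because its image lies in an embedded ball of $\mathbb T$. Each non-trivial deck transformation moves every point by at least $10L/C$. This gives Property 1.

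For Property 3, we apply Lemma \ref{nearflat} at the points with $|x| \ge \ell/4$. In the torus end, the error term is $O(|x|^{-2\tau-4})$, and so (\ref{torus}) gives $V(x) \le \omega + C |x|^{-p}$. In a spherical end there is an extra error $O(L^{-4})$, which is absorbed by the positive term $L^{-2}$ in (\ref{sphere}). So the same bound holds there. Unit balls in the round part have volume less than $\omega$, so $e_L = 0$ on the part $|x| \ge 3L$ of a spherical end. Outside the regions $|x| \ge \ell/2$, all nearby unit balls are balls of $M$, and there $e_L = 0$ by hypothesis. Altogether,
$$ \sup e_L \le C \ell^{-p}, \qquad \int_{M_L} e_L \le C \ell^{n-p}. $$
Both tend to zero, and Lemma \ref{closing} is proved.

\section{Examples with negative scalar curvature}

\begin{prop} Let $X$ be any closed $n$-manifold, $n \ge 3$. Then $\RR^n \# X$ has an asymptotically flat metric with $V < \omega$ everywhere, whose scalar curvature is as negative as we like at some point.
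\end{prop}

\begin{proof} On $\RR^n$, consider the metric $u^{4/(n-2)} g_0$, where $u = 1 + (1 + |x|^2)^{-(n-2)/2}$. It is asymptotically flat. Its scalar curvature is positive and comparable to $(1+|x|)^{-n-2}$, while $|\nabla^k \Rm|^2 \le C (1+|x|)^{-2n}$ for $k \le 2$. Multiply all lengths by a big number $\Lambda$. In Lemma \ref{nearflat}, the main term scales like $\Lambda^{-2}$, and the error is at most $C \Lambda^{-4} (1+|x|)^{-2n}$. So the rescaled metric $g$ has $V < \omega$ everywhere.

Fix a metric on the complement of a ball in $X$ whose scalar curvature is negative somewhere. Scale it by a small factor $s$, and glue it in place of $B(0,s)$. We can do this so that the new piece has diameter $O(s)$ and volume $O(s^n)$. A unit ball which meets the new piece lies in the union of that piece and a $g$-ball of radius $1 + O(s)$, with center in a fixed compact set. By compactness, its volume is less than $\omega$ when $s$ is small. The other unit balls do not change. The minimum of the scalar curvature tends to $-\infty$ as $s \to 0$. \end{proof}

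For instance, Theorem \ref{main} has content on $\RR^n \# T^n$. This manifold has no asymptotically flat metric with $\Scal \ge 0$, since the usual conformal compactification would lead to a metric of positive scalar curvature on $T^n$. So the theorem cannot be proved by deforming the metric until the classical positive mass theorem applies.

\section{Open problems}

The most natural remaining question is whether the Euclidean constant is the true threshold in Theorem \ref{guth}.

\begin{ques} Suppose that a complete Riemannian $n$-manifold has $V \le (1-\delta) \omega$. Is its Uryson $(n-1)$-width bounded in terms of $n$ and $\delta$?
\end{ques}

Section 3 uses no topology, so the main difficulty lies in Lemma \ref{weight}. Large width gives a non-trivial map to a complex of high dimension, and not to $\RR^n$. To follow Section 2, one would need a Brenier map with the sharp constant for $n$-dimensional surfaces of arbitrary codimension. We do not know how to construct one.

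\begin{ques} Does Theorem \ref{main} hold for one asymptotically flat end if the other ends are only assumed to be complete?
\end{ques}

\begin{ques} Is there an analogue of Theorem \ref{main} for asymptotically hyperbolic manifolds whose $R$-balls have at most the hyperbolic volume?
\end{ques}

Our proof of positivity goes through a compactness argument, and it gives no explicit bound.

\begin{ques} Can the mass be bounded below in terms of the deficit $\omega - V$? Is there a Penrose inequality under the hypothesis $V \le \omega$?
\end{ques}

\section{Appendix: the volume of a nearly flat ball}

\begin{proof}[Proof of Lemma \ref{nearflat}] Write $\exp_x^* g = g_0 + \gamma$ on the unit ball of $T_x M$. The standard estimates for normal coordinates, which come from the Jacobi equation, give $\| \gamma \|_{C^2} \le C \epsilon$. The exponential map takes this ball onto $B(x,1)$, and so
$$ V(x) \le \omega + \frac12 \int_{|z|<1} \tr \gamma + C \epsilon^2 . $$
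Define
$$ \kappa(z) = \frac{1}{2(n-1)} \int_{|z|}^1 ( s^{2-n} - s ) \, ds . $$
This function is non-negative and lies in $W^{2,1}$ of the unit ball. It vanishes on the unit sphere together with its gradient. A direct computation gives
$$ \nabla^2 \kappa - (\Delta \kappa) g_0 = - \tfrac12 g_0 + \tfrac12 |z|^{-n-1} z \otimes z . $$
By the Gauss lemma, $\gamma_z(z,z) = 0$. Integrating by parts twice, we get
$$ \int_{|z|<1} \kappa \, \mathcal S(\gamma) = - \frac12 \int_{|z|<1} \tr \gamma . $$
By (\ref{linear}), $\mathcal S(\gamma) = \Scal \circ \exp_x + O(\epsilon^2)$, and the lemma follows. \end{proof}

\end{document}
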